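\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}
\newtheorem{conj}{Conjecture}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\hT}{\widehat\Theta}

\begin{document}

\begin{center}
{\Large\bf Unbounded Spin 2 Gaps from Einstein Manifolds\\[2mm] of Every Dimension $n\geq5$}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Collins, Jafferis, Vafa, Xu and Yau conjectured that closed Einstein $n$-manifolds with $\Ric=(n-1)g$ obey a universal lower bound on the diameter and a universal upper bound on the first Laplace eigenvalue. Counterexamples have recently appeared for $n=4$ and $n=7$. We give a single gluing construction which produces counterexamples for every $n\geq5$, and we compute the rate at which the first eigenvalue diverges. The conjecture therefore holds exactly when $n\leq3$. The case $n=5$ gives smooth $AdS_5\times M^5$ solutions of classical type IIB supergravity with an arbitrarily large spin 2 gap.
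\end{abstract}

\section{Introduction}

Can the internal space of an AdS vacuum be much smaller than the AdS radius? For Freund--Rubin vacua this is a question about Einstein manifolds. In type IIB supergravity, for instance, a closed spin five-manifold $M$ with $\Ric=4g$ gives a solution $AdS_5\times M$ of unit AdS radius. An eigenvalue $\lambda$ of the scalar Laplacian of $M$ gives a massive graviton, to which holography assigns a spin 2 operator with $\Delta(\Delta-4)=\lambda$. A large spin 2 gap thus means a large first eigenvalue $\lambda_1$, or equivalently a small diameter $D$.

Collins, Jafferis, Vafa, Xu and Yau \cite{CJVXY} bounded the gap for sphere quotients and for large classes of Sasaki--Einstein manifolds. This led them to the following proposal.

\begin{conj}[\cite{CJVXY}]\label{conj}
For each $n$ there is a constant $C_n$ such that $D\geq 1/C_n$ and $\lambda_1\leq C_n$ for every closed $n$-manifold with $\Ric=(n-1)g$.
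\end{conj}

The conjecture is true for spherical space forms \cite{CJVXY,GLLM}, and hence for $n\leq3$. A proof for all Sasaki--Einstein manifolds has been announced in \cite{Aikot}. On the other hand, two families of counterexamples have been found very recently. Building on the orientifold vacua of \cite{Cribiori}, the authors of \cite{Aikot} announce a machine-checked construction of nearly parallel $G_2$ manifolds of arbitrarily small diameter. It rests on a first order equation special to $n=7$. For $n=4$, Einstein metrics of arbitrarily small diameter on $S^4$ are constructed in \cite{Kerr} from the Kerr metric. Products of these examples cover the dimensions $4a+7b$. This leaves $n=5,6,9,10,13,17$, where to our knowledge no counterexample was known. The first of these is the dimension relevant to D3 branes, from which much of the evidence in \cite{CJVXY} came.

In this paper we treat all dimensions $n\geq5$ at once.

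\begin{thm}\label{main}
Let $n\geq5$. Let $c_n$ be the root in $(0,\frac12)$ of $4c^2-2(3n-4)c+3n-8=0$, and put
$$\kappa_n=\frac{2\sqrt{1-c_n^2}}{(n-2)\,c_n}.$$
For every sufficiently large even integer $K$ there is a smooth closed connected spin $n$-manifold $M_K$ with a metric satisfying $\Ric=(n-1)g$, such that as $K\to\infty$
$$D=(D_0+o(1))\sqrt{\frac{\kappa_n}{(n-1)K}},\qquad \lambda_1=\Big(\frac{(n-1)\pi^2}{\kappa_n}+o(1)\Big)K .$$
Here $D_0$ is the diameter of a fixed flat three-dimensional orbifold.
\end{thm}

The proof is independent of \cite{Aikot,Kerr}. Together with \cite{Kerr}, the theorem shows that {\it Conjecture \ref{conj} holds if and only if} $n\leq3$. For $n=5$ we have $c_5=(11-\sqrt{93})/4$, so that the solutions $AdS_5\times M_K$ have
$$\lambda_1\approx21.3\,K,\qquad \Delta_1=2+\sqrt{4+\lambda_1}\approx4.62\,\sqrt K .$$

The manifolds are small torus fibrations over a flat orbifold $T^3/\Z_2^4$, completed by Atiyah--Hitchin and Taub--NUT cores. The former have negative mass and the latter positive mass. To first order, each core produces a constant but anisotropic Ricci tensor in the surrounding flat space, and we need these tensors to add up to a positive multiple of the metric. We achieve this by using fibre circles of two different sizes, $K^{-1}$ and $K^{-2}$. Atiyah--Hitchin cores for the first circle lie over points of the base, and those for the second lie over curves. One Taub--NUT core shrinks the cycle which winds once around the first circle and $K$ times around the second. All these sources then have strength of order $K^{-1}$, and the Einstein constant is of that order while the diameter stays bounded. Each dimension beyond five requires one more circle and one more Taub--NUT core.

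Several ingredients come from earlier work. Gluing these two instantons into a circle bundle over a punctured flat three-torus is due to Foscolo \cite{Foscolo}, in the hyperk\"ahler setting and following the picture of Sen \cite{Sen}. The idea that the negative mass of the Atiyah--Hitchin space can make an Einstein manifold small is that of \cite{Cribiori,Aikot}. The arrangement of three families of curves that we use, with two-dimensional Green's functions producing positive Ricci curvature at first order, appears in Firester's four-manifolds with $2<\Ric<4$ and small diameter \cite{Firester}. Solving modulo finitely many obstructions and then computing them is a standard strategy, used for Einstein metrics in \cite{Biquard,BK}. What is new here is a configuration for which all the obstructions can be cancelled, and the analysis of the second order Einstein equation on it.

Section 2 constructs the manifolds and approximate Einstein metrics on them. Section 3 corrects these to exact solutions and computes $D$ and $\lambda_1$. Section 4 discusses what the result does and does not imply for holography.

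\section{Approximate Einstein metrics on torus fibrations}

We put
$$k=n-3,\qquad m=n-5,\qquad \delta=1/K,\qquad L=\log K ,$$
where $K$ is even. We work in units in which the base has size one, and look for an Einstein constant $\delta\kappa$. The construction depends on parameters
$$P=(a,b,S,\kappa),\qquad t=(t_0,\dots,t_m),\quad 0<t_0<\dots<t_m<1,$$
where $a,b,\kappa>0$ and $S$ is a positive symmetric $m\times m$ matrix. They range over a compact set, chosen independently of $K$ in section \ref{balance}. All estimates are uniform on this set. For $n=5$ the matrix $S$ and $t_1,\dots,t_m$ are absent. We fix a cutoff function $\zeta\geq0$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$.

\subsection{Some generalities}

Let $(r,\vartheta,\varphi)$ be polar coordinates on $\R^3$ and let $y$ have period $2\pi\ell$. Consider
\begin{equation}\label{GH}
V|dx|^2+V^{-1}\Big(dy+\frac\mu2\cos\vartheta\,d\varphi\Big)^2,\qquad V=1+\frac{\mu}{2r},
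\end{equation}
where $y\pm\frac\mu2\varphi$ are the smooth fibre coordinates along the two halves of the polar axis. We use the following known facts. For (b) see \cite{AH,GM}, and for (c) see \cite{Hitchin} and \cite[\S7]{HHM}.

\begin{thm}\label{known}
(a) For $\mu=\ell$, \eqref{GH} extends to a complete hyperk\"ahler metric on $\R^4$, the Taub--NUT (TN) metric. The $x_i$ are smooth harmonic functions on it.

(b) The Atiyah--Hitchin (AH) manifold is complete and hyperk\"ahler. Up to terms which decay exponentially with all derivatives, its end is the quotient of \eqref{GH} with $\mu=-4\ell$ by
\begin{equation}\label{inv}
(\vartheta,\varphi,y)\mapsto(\pi-\vartheta,\varphi+\pi,-y).
\end{equation}
It has an isometric $SO(3)$ action, which contains the shifts of $\varphi$ and the map $(\vartheta,\varphi,y)\mapsto(\pi-\vartheta,-\varphi,y)$. The singular orbit is an $\R P^2$, and a small loop linking it does not lift to a closed loop in the double cover \eqref{GH}.

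(c) The space of $L^2$ harmonic two-forms has dimension one on TN and is zero on AH.
\end{thm}

Below $\Delta=-\nabla^*\nabla$, and $\Delta_L=\nabla^*\nabla+\dots$ is the Lichnerowicz Laplacian. The linearized Ricci tensor is
\begin{equation}\label{DRic}
\Ric'(h)=\tfrac12\Delta_Lh+\tfrac12\pounds_{Bh}\,g,\qquad Bh=\operatorname{div}h-\tfrac12\nabla\tr h .
\end{equation}
In flat space, let $u$ be a function and $A$ a one-form, both pulled back from a three-dimensional subspace with metric $\Pi$. Let $\nu$ be a constant unit covector orthogonal to that subspace. Then $B(u(\Pi-\nu^2))=0$, and
\begin{equation}\label{lin}
\Ric'\big(u(\Pi-\nu^2)\big)=-\tfrac12(\Delta u)(\Pi-\nu^2),\qquad \Ric'(2A\nu)=0\quad\text{if }d*dA=0 .
\end{equation}

\subsection{The manifolds}\label{mfd}

\paragraph{The base.} On $T^3=\R^3/4\Z^3$ consider $\sigma_0(x)=-x$ and
$$\sigma_1(x)=(x_1,-x_2,2-x_3),\quad \sigma_2(x)=(2-x_1,x_2,-x_3),\quad \sigma_3(x)=(-x_1,2-x_2,x_3).$$
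They generate $G\cong\Z_2^4$. Adding the cyclic permutations of the coordinates gives $\widehat G=G\rtimes\Z_3$. The element $\tau=\sigma_1\sigma_2\sigma_3$ is translation by $(2,2,2)$. For distinct $i,j\geq1$, each of $\sigma_i\sigma_j$, $\sigma_0\sigma_i$ and $\sigma_0\sigma_i\sigma_j$ shifts some coordinate by $2$. So only five nontrivial elements of $G$ have fixed points:
\begin{itemize}
\item each of $\sigma_1,\sigma_2,\sigma_3$ fixes four circles, and we call these twelve disjoint circles {\it rods};
\item $\sigma_0$ fixes the eight points $\{0,2\}^3$;
\item $\sigma_0\tau$ fixes the eight points $\{1,3\}^3$.
\end{itemize}
The diagonal $\mathcal D=\{z(1,1,1):z\in\R/4\Z\}$ has stabilizer $\langle\sigma_0,\tau,\Z_3\rangle$. Its four images under $\widehat G$ are disjoint from each other and from the rods, and they contain all sixteen isolated fixed points.

\paragraph{The fibre.} Let $\R^k$ have coordinates $y_i$ and basis $e_i$, with $S$ acting on the span of $e_3,\dots,e_k$. Set
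$$\ell_1=\delta a,\quad \ell_2=\delta^2b,\quad v_0=\ell_1e_1+K\ell_2e_2=\delta(ae_1+be_2),\quad v_j=\delta Se_{j+2}\ \ (1\leq j\leq m).$$
Let $\Lambda$ be the lattice with basis $\ell_1e_1,\ell_2e_2,v_1,\dots,v_m$, and let $T^k=\R^k/2\pi\Lambda$. Each of $v_0,\dots,v_m$ is primitive in $\Lambda$. The group $\widehat G$ acts on $T^k$ by the representation $\chi$ which is trivial on $\Z_3$ and has
$$\chi(\sigma_0)=\diag(-1,1,1,\dots,1),\qquad \chi(\sigma_i)=\diag(-1,-1,1,\dots,1)\quad(i=1,2,3).$$

\paragraph{Twisting along the diagonals.} Define a step function $N:\R/4\Z\to\Lambda$ by
$$N(z)=-2\ell_1e_1-K\ell_2e_2+\sum_{t_j<z}v_j\quad(0<z<1),$$
$$N(-z)=\chi(\sigma_0)N(z),\qquad N(z+2)=\chi(\tau)N(z).$$
It does not jump at $z=1,3$, because its $e_2$ component vanishes there. We call its jump points on $\mathcal D$, and their images under $\widehat G$, the {\it point sources}. We write the jump at $p$ as $\mu_p\nu_p$, with a mass $\mu_p$ and a unit vector $\nu_p$:
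\begin{equation}\label{charges}
\begin{gathered}
(\mu,\nu)=(-4\ell_1,e_1)\ \text{ at }0,\qquad (\mu,\nu)=(|v_j|,v_j/|v_j|)\ \text{ at }p_j=t_j(1,1,1),\\
\mu_{\sigma p}=\mu_p,\qquad \nu_{\sigma p}=\det(d\sigma)\,\chi(\sigma)\nu_p\qquad(\sigma\in\widehat G).
\end{gathered}
\end{equation}
The orbit of $0$ has $8$ points and that of each $p_j$ has $16$. The jumps around a diagonal sum to zero, so $\sum_p\mu_p\nu_p=0$.

Take the product $T^k$ bundle over the complement of the diagonals, with the action $(x,y)\mapsto(\sigma x,\chi(\sigma)y)$. Let $\varphi$ be the right-handed angle about $\mathcal D$. Extend the bundle across $\mathcal D$, away from the sources, by declaring $y'=y+N\varphi$ to be a smooth fibre coordinate. The symmetries of $N$ show that the stabilizer of $\mathcal D$ acts smoothly. Transporting this by $\widehat G$ gives an equivariant bundle $\mathcal T$ over the complement of the point sources.

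\paragraph{Twisting along the rods.} Near the rod $\{(x_1,0,1)\}$ write $x_2+i(x_3-1)=re^{i\varphi}$. In the space with coordinates $(x_2,x_3,y_1)$, let $d$ be the distance to the two {\it poles} $r=0$, $y_1\in\{0,\pi\ell_1\}$. Remove the set $d=0$. Reglue the $y_2$ circle along the rest of $r=0$, by declaring $y_2\mp2\ell_2\varphi$ to be smooth where $0<\pm y_1<\pi\ell_1$. This respects the stabilizer $\langle\sigma_1,\sigma_0\sigma_2\rangle$ of the rod, so we can transport it to all rods. Call the result $\widehat{\mathcal T}$.

The action of $G$ on $\widehat{\mathcal T}$ is free. Indeed, the fixed points of $\sigma_0,\dots,\sigma_3$ have been removed. Over $(1,1,1)$ the element $\sigma_0\tau$ fixes $y_1$ and shifts $\varphi$ by $\pi$, so it shifts $y_1'=y_1-\ell_1\varphi$ by half a period.

\paragraph{The cores.} The manifold $\widehat{\mathcal T}/G$ has three kinds of ends.
\begin{itemize}
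\item Near $p_j$ it is $(\R^4\setminus0)\times T^{k-1}$, since $v_j$ is primitive. We fill it in with TN.
\item Near $0$, the $y_1$ circle is twisted as in \eqref{GH} with $\mu=-4\ell_1$, and $\sigma_0$ acts on it by \eqref{inv}. The other circles are untwisted, with coordinates $y_2-K\ell_2\varphi,y_3,\dots,y_k$. These are fixed by $\sigma_0$ because $K$ is even. We fill in AH$\,\times T^{k-1}$.
\item Near a pole, the $y_2$ circle is twisted over $(x_2,x_3,y_1)$ as in \eqref{GH} with $\mu=-4\ell_2$, where $y=y_2$ at one pole and $y=-y_2$ at the other. The element $\sigma_1$ acts by \eqref{inv}. The element $\sigma_0\sigma_1\sigma_2$ acts by $x_1\mapsto x_1+2$ and $(\vartheta,\varphi,y)\mapsto(\pi-\vartheta,-\varphi,y)$. By Theorem \ref{known}(b) it extends to a free isometric involution of AH$\,\times(\R/4\Z)\times T^m$, and we fill in the quotient.
\end{itemize}
This defines a smooth closed connected manifold $M=M_K$. The action of $\Z_3$ and the translations of $y_3,\dots,y_k$ extend over the cores. A tensor on $M$ preserved by all of these will be called {\it invariant}.

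\subsection{Spin structure}

At a pole we may compose the gluing map with $y_2\mapsto y_2+\pi\ell_2$. This preserves \eqref{GH} and commutes with the symmetries, so it affects none of the later estimates. We use this freedom to make $M$ spin.

An equivariant connection $\hT$, such as the one in section \ref{linsol}, gives a coframe $(dx,\hT)$ on $\widehat{\mathcal T}$. Each $\sigma_i$ reverses four of its first five elements, so the $\sigma_i$ lift to anticommuting involutions $\tilde\sigma_i\in Spin(n)$. We choose $\tilde\sigma_1,\tilde\sigma_2,\tilde\sigma_3$ to be permuted by $\Z_3$. As motions of $\R^3$, the $\sigma_i$ generate a group $\Gamma$ with $\Gamma/4\Z^3=G$, and their commutators are the translations by $\pm4$ along the axes. Hence the pairs $(\sigma_i,\tilde\sigma_i)$ are commuting involutions modulo the normal subgroup $\{(4w,(-1)^{w_1+w_2+w_3}):w\in\Z^3\}$. This subgroup has index at most $16=|G|$ in the group they generate, which therefore projects isomorphically to $\Gamma$. The resulting homomorphism $\Gamma\to Spin(n)$ defines a spin structure on $\widehat{\mathcal T}/G$. We twist it by the double cover in which $y_2$ has period $4\pi\ell_2$. This cover exists because the integers $K$ and $\pm2$ in the regluing maps are even.

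The spin structure extends over the TN cores, where the missing set has codimension four. In an AH core the missing set is connected of codimension two. There is then a single obstruction in $\Z_2$, evaluated on a linking loop. By Theorem \ref{known}(b), it changes when the lift of \eqref{inv} changes sign. At the origin we remove it by choosing the sign of $\tilde\sigma_0$. At a pole, the shift $y_2\mapsto y_2+\pi\ell_2$ conjugates $\sigma_1$ into its product with a full turn of $y_2$, on which our twist is $-1$. So one of the two gluings is unobstructed. We use it, and transport the choice by $\Z_3$.

\subsection{The linearized solution}\label{linsol}

Fix $r_0>0$ small compared with $a$, with the distances between point sources, and with the distances between the rods and diagonals.

\paragraph{Fields of the point sources.} Let $\mathcal G$ be the mean zero Green's function of $T^3$ with pole $1/2r$, so that $\Delta\mathcal G=2\pi/64$ away from the pole. Put $u_p=\mu_p\mathcal G(x-p)$. Near a source on $\mathcal D$ we have the monopole connection
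$$\Theta^p=dy+\big(\bar N+\tfrac12\mu_p\nu_p\cos\vartheta\big)d\varphi,\qquad d\Theta^p=\mu_p\nu_p*d(1/2r),$$
where $\bar N$ is the mean of the two adjacent values of $N$. We transport it to the other sources by $\widehat G$. We claim that $\mathcal T$ has an equivariant connection $\Theta$ with
$$d\Theta=\sum_p\nu_p*du_p .$$
The right side is closed because $\sum\mu_p\nu_p=0$. Take any equivariant connection equal to $\Theta^p$ near each $p$. Its curvature differs from the right side by a smooth closed equivariant two-form on $T^3$. Each component of the harmonic part of this form is multiplied by the same sign under $\sigma_1,\sigma_2$ and $\sigma_3$, and no nonzero constant two-form has that property. So the difference is exact, and we add an equivariant primitive.

Adding an exact form, we arrange that the smooth form $A_p=\Theta-\Theta^p$ is in radial gauge near $p$. Thus $A_p$ vanishes at $p$ and its first derivative there is antisymmetric. Since $N/\delta$ does not depend on $K$, we can take $(\Theta-dy)/\delta$ independent of $K$ and smooth in the parameters.

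\paragraph{Fields of the rods.} The four rods of $\sigma_1$ give eight poles in the torus with coordinates $(x_2,x_3,y_1)$, which has volume $32\pi\ell_1$. Let $U_1$ be $-4\ell_2$ times the sum of the eight mean zero Green's functions with pole $1/2d$. Define $U_2,U_3$ cyclically. Away from the poles,
$$-\tfrac12\Delta U_i=\ell_2/\ell_1=\delta b/a .$$
The average of $U_i$ over $y_1$ is $\delta$ times a $K$-independent function with logarithmic singularities on the rods. The other Fourier modes decay exponentially in $r/\delta$.

The two poles on a rod have opposite magnetic charges. Near the rod $\{(x_1,0,1)\}$ we therefore put
$$u^-=-2\ell_2\sum_{j\in\Z}\frac{(-1)^j}{\sqrt{r^2+(y_1-j\pi\ell_1)^2}},\qquad \beta=-\Big(\int_r^\infty\partial_{y_1}u^-\,r\,dr\Big)d\varphi .$$
The harmonic function $u^-$ has mean zero in $y_1$, so $u^-$ and $\beta$ also decay exponentially in $r/\delta$. Differentiating gives $d\beta=*du^-$. On the axis the coefficient of $d\varphi$ is locally constant, is odd in $y_1$, and jumps by $-4\ell_2$ at $y_1=0$. It thus equals $\mp2\ell_2$, as our regluing requires.

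We multiply $\beta$ and the nonconstant $y_1$ modes of $U_i$ by $\zeta(r/r_0)$. This causes errors exponentially small in $K$, which are negligible below. Transporting $\beta e_2$ to all rods, we obtain a smooth equivariant form $\hT=\Theta+\beta e_2$ on $\widehat{\mathcal T}$.

\paragraph{The outer metric.} Away from the cores we use the $\widehat G$-invariant metric
$$g_{out}=|dx|^2+|\hT|^2+\sum_pu_p\big(|dx|^2-(\nu_p\cdot\hT)^2\big)+\sum_{i=1}^3U_i\big(|dx|^2-dx_i^2+\hT_1^2-\hT_2^2\big).$$
In a local gauge $\hT=dy+A$, its first order deviation from $g_{flat}=|dx|^2+|dy|^2$ is
\begin{equation}\label{h1}
h_1=2A\cdot dy+\sum_pu_p\big(|dx|^2-(\nu_p\cdot dy)^2\big)+\sum_iU_i\big(|dx|^2-dx_i^2+dy_1^2-dy_2^2\big).
\end{equation}
Every term is of the form \eqref{lin}. Write
$$(c,s)=\frac{(a,b)}{\sqrt{a^2+b^2}},\qquad w=\frac\pi4\sqrt{a^2+b^2},\qquad Q=\frac\pi4\sum_{j=3}^{k}\frac{(Se_j\cdot dy)^2}{|Se_j|}.$$
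Using $-\frac12\Delta u_p=-\pi\mu_p/64$ and summing over the orbits, we find $\Ric'(h_1)=\delta\mathcal R$, where
\begin{equation}\label{R}
\mathcal R=\Big(\frac{2s}c+2wc-w-\tr Q\Big)|dx|^2+\Big(\frac{3s}c-2wc+wc^2\Big)dy_1^2+\Big(ws^2-\frac{3s}c\Big)dy_2^2+Q .
\end{equation}

The group $G$ acts on $dx_1,dx_2,dx_3,dy_1,dy_2$ by five distinct nontrivial characters. So the space $\mathcal S$ of $\widehat G$-invariant constant symmetric tensors is spanned by $|dx|^2$, $dy_1^2$, $dy_2^2$ and the quadratic forms in $dy_3,\dots,dy_k$. Its dimension equals the number of parameters in $P$.

\begin{thm}\label{zero}
The map $E(P)=\mathcal R-\kappa g_{flat}\in\mathcal S$ has a nondegenerate zero $P_*$, at which $c=c_n$, $\kappa=\kappa_n$, and $S$ is a multiple of the identity.
\end{thm}

\begin{proof}
The last block of $E=0$ is solved by $S=(4\kappa/\pi)I$. The derivative of $Q$ there is $\dot S\mapsto\frac\pi4(2\dot S-\diag\dot S)$, which is invertible. We can thus eliminate $S$ and put $\tr Q=m\kappa$. The three remaining equations are linearly equivalent to
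$$w(1-2c)=2\kappa,\qquad \frac{2s}c=(n-2)\kappa,\qquad ws^2=\frac{3n-4}2\,\kappa .$$
Eliminating $w$ between the first and the third gives $4(1-c^2)=(3n-4)(1-2c)$. This is the quadratic equation in Theorem \ref{main}, whose left side equals $3n-8>0$ at $c=0$ and $-3$ at $c=\frac12$. It therefore has a simple root in $(0,\frac12)$. The second equation then determines $\kappa>0$ and the first determines $w>0$. Each step is nondegenerate.
\end{proof}

\subsection{Estimates of the error}

Let $\epsilon$ denote the local core size, which is $\delta^2$ near the rods and $\delta$ elsewhere. Fix a large constant $C_0$. Let $\rho$ be a smooth invariant function on $M$, comparable to $\delta+r$ near a point source, to $\delta^2+d$ near a rod, to $\epsilon$ inside the cores, and to $1$ elsewhere. We take $\rho=r$ for $C_0\delta\leq r\leq2r_0$ near a point source, and $\rho=d$ for $C_0\delta^2\leq d\leq2r_0\delta$ near a pole. Put
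$$q=\delta L+\epsilon/\rho .$$
In this subsection $T=O(f)$ means $|\nabla^jT|\leq C_j\rho^{-j}f$ for all $j$. Local estimates are always made on balls of radius a small multiple of $\rho$, after unwrapping the short circles. Outside the cores such a ball has a gauge in which
$$h_1=O(q),\qquad g_{out}=g_{flat}+h_1+O(q^2).$$

Near a pole, let $g_{core}$ be the product of the AH metric, with $\ell=\ell_2$, and the flat metric. Let $H$ be what is left of \eqref{h1} after removing the linearization of \eqref{GH}. We regard its components as those of a tensor in the coframe of \eqref{GH}, in which $dy$ is replaced by the monopole connection. Then $H=O(\delta L)$ for $d\leq2r_0\delta$.

Near a point source $p$ we need to be slightly more accurate. Let $H_p$ be the part of \eqref{h1} which is regular at $p$, with magnetic term $2A_p\cdot dy$. All its derivatives are bounded by multiples of $\delta$. We have $A_p(p)=0$, and $U_1=U_2=U_3$ at $p$ by symmetry. Hence $g_{flat}+H_p(p)=\Omega^2|dx|^2+|dy|_p^2$ for a constant $\Omega$ and an inner product $\langle\,,\rangle_p$ on $\R^k$. We build the core from this constant metric:
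$$g_{core}=V\Omega^2|dx|^2+|\Theta^p|_p^2+(V^{-1}-1)\frac{\langle\nu_p,\Theta^p\rangle_p^2}{|\nu_p|_p^2},\qquad V=1+\frac{\mu_p|\nu_p|_p}{2\Omega r}.$$
At $p_j$ this is smooth and locally isometric to TN$\,\times\R^{k-1}$. At the origin, $\sigma_0$-invariance keeps $e_1$ orthogonal to the other $e_i$, and we replace the four-dimensional factor by the exact AH metric. In both cases we let $H=H_p-H_p(p)=O(\delta\rho)$, written in the coframe $(dx,\Theta^p)$.

At every core, $g_{core}$ is Ricci flat, $g_{out}=g_{core}+H+O(q^2)$ for $\rho\geq C_0\epsilon$, and the flat space linearization satisfies $\Ric'(H)=\delta\mathcal R$. Let $\eta$ be a cutoff which vanishes for $\rho\leq C_0\epsilon$ and equals $1$ for $\rho\geq2C_0\epsilon$. Define
$$g_0=g_{core}+\eta H$$
for $r\leq r_0$ near the point sources and for $d\leq r_0\delta$ near the poles. Interpolate to $g_{out}$ between these radii and twice these radii, where $q\leq C\delta L$, and put $g_0=g_{out}$ elsewhere. For $J\in\mathcal S$, let $\widehat J$ be $\eta$ times the tensor with components $J$ in the coframe $(dx,\hT)$.

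\begin{thm}\label{error}
The metric $g_0$ is smooth and invariant, its curvature is $O(q\rho^{-2})$, and
$$\rho^2\big(\Ric(g_0)-\delta\kappa g_0-\delta\widehat{E(P)}\big)=O\big(\delta^2L^2+\delta^3L/\rho\big).$$
\end{thm}

\begin{proof}
The first two claims follow from the construction. In the outer and interpolation regions, $g_0=g_{flat}+h_1+O(\delta^2L^2)$ with $h_1=O(\delta L)$. There the estimate follows from \eqref{R}. In the inner regions with $\eta=1$, we expand about $g_{core}$, which is Ricci flat and is flat up to $O(\epsilon/\rho)$. This gives
$$\Ric(g_0)=\delta\mathcal R+O(\rho^{-2}qf_H),$$
where $f_H=\delta\rho$ near a point source and $f_H=\delta L$ near a pole. In both cases $qf_H\leq C(\delta^2L^2+\delta^3L/\rho)$. Replacing $g_{flat}$ by $g_0$, or changing the coframe, alters the terms of size $\delta$ by $O(\delta q)$, which is harmless. Finally, where $\eta\neq1$ the function $q$ is comparable to $1$. There it suffices to note that $\rho^2\Ric(g_0)=O(f_H)$ and $\rho^2\delta=O(\delta^3)$.
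\end{proof}

\section{Dimension gaps for the exact Einstein metrics}

We look for an invariant metric $g=g_0+h$ solving the equation in DeTurck gauge,
\begin{equation}\label{Phi}
\Phi(g):=\Ric(g)-\tfrac12\pounds_Xg-\delta\kappa g=0,\qquad X^c=g^{ab}\big(\Gamma(g)-\Gamma(g_0)\big)^c_{ab}.
\end{equation}
The linearization of $\Phi$ at $g_0$ is $\mathcal L=\frac12\Delta_L-\delta\kappa$. It has two kinds of approximate zero modes: the constant tensors $\mathcal S$, and the motions of the TN cores along the diagonal. We first solve \eqref{Phi} modulo these. We then remove the first kind by adjusting $P$ and the second by adjusting $t$.

\subsection{Zero modes of the cores}

Let $\xi$ be a nonzero linear function of $x$ on TN. Since $\xi$ is harmonic and the metric is Ricci flat, $\nabla^2\xi$ is traceless, divergence free, and annihilated by $\Delta_L$. It decays like $r^{-2}$, and it is nonzero because $|d\xi|$ is not constant. We show that there are no other decaying zero modes, even after adding flat directions. In this subsection the cores have unit size and $\rho\geq1$ equals $r$ on the end.

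\begin{thm}\label{liouville}
Let $Y$ be TN or AH, and let $h$ be a symmetric tensor on $Y\times\R^l$ with $|h|\leq C\rho^{-1/4}$. Suppose that $\Delta_Lh=0$ if $Y$ is AH, and that $\Delta_Lh=\gamma\,\zeta(r)\nabla^2\xi$ for a constant $\gamma$ if $Y$ is TN. In the first case $h=0$. In the second case $\gamma=0$ and $h$ is the Hessian of a linear function of $x$.
\end{thm}

\begin{proof}
We first improve the decay. For $\rho\geq R$ with $R$ large, Kato's inequality gives $\Delta|h|\geq-C\rho^{-3}|h|$, while $\rho^{-1/8}$ and $\rho^{-7/8}$ are strict supersolutions of $\Delta+C\rho^{-3}$. Choose $A$ so that $|h|\leq A\rho^{-7/8}$ on $\rho=R$. Suppose that $\rho^{1/8}(|h|-A\rho^{-7/8})$ has a positive supremum on $\rho\geq R$. This supremum is approached at bounded $\rho$. After translating in $\R^l$ and passing to a limit of $h$, it is attained at an interior point, contradicting the maximum principle. Hence $|h|\leq C\rho^{-7/8}$, and elliptic estimates give $|\nabla^jh|\leq C_j\rho^{-7/8-j}$.

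Orient $Y$ so that $\Lambda^+$ is spanned by parallel forms. The traceless symmetric tensors on $Y$ are the sections of $\Lambda^+\otimes\Lambda^-$, that is, triples of anti-self-dual forms, and $\Delta_L$ acts on them as the Hodge Laplacian. On all other components of $h$ it acts as $\nabla^*\nabla$. In particular the $Y$ part of $\Delta_L$ is nonnegative.

Let $z$ be the coordinate on $\R^l$, and let $\phi$ be any $z$-derivative of $h$ of positive order. Then $\Delta_L\phi=0$, and $\phi$ is square integrable on $Y$, uniformly in $z$. Integration by parts gives $\int|\partial_z(\psi\phi)|^2\leq\int|d\psi|^2|\phi|^2$ for every compactly supported $\psi(z)$. Iterating this inequality,
$$\int_{|z|\leq T}|\partial_z^{j+1}h|^2\leq C_jT^{l-2j}.$$
Letting $T\to\infty$ with $2j>l$ shows that $h$ is polynomial in $z$. Being bounded, it is independent of $z$.

We can now integrate by parts on $Y$, with no boundary terms in view of the decay. Pairing the equation with $\nabla^2\xi$ gives $\gamma=0$. Pairing it with $h$ shows that the three anti-self-dual forms are closed, and that the other components are parallel and hence zero. A closed anti-self-dual form $\phi$ satisfies the refined Kato inequality $|\nabla\phi|^2\geq\frac32|d|\phi||^2$ \cite{Seaman}. So $\Delta|\phi|^{1/2}\geq-C\rho^{-3}|\phi|^{1/2}$ wherever $\phi\neq0$. The comparison in the first paragraph gives $|\phi|\leq C\rho^{-7/4}$, and thus $\phi\in L^2$. By Theorem \ref{known}(c), the space of solutions $h$ is zero on AH and has dimension at most three on TN. The Hessians $\nabla^2x_i$ span it.
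\end{proof}

\subsection{Estimates of the linearized operator}

Put $\alpha=1/100$. We use a weight $W$ which is comparable to $1$ away from the point sources and rods. Within distance $r_0$ of a point source we take $W=\rho^{-1/4}$. Within distance $r_0$ of a rod we take
$$W=2-(\delta^2+r^2)^{\alpha/2}+\omega,\qquad \omega=\delta^{2\alpha}\,\zeta\Big(\frac d{r_0\delta}\Big)\Big(\frac\delta\rho\Big)^{1/2},$$
with the cutoff equal to $1$ in the cores. Thus $C^{-1}\leq W\leq C\delta^{2\alpha-1/2}$.

Call the part of these $r_0$-neighbourhoods where $\rho\geq R\epsilon$ the {\it necks}. The weight is a barrier there: given $C_1$, for $R$ large and then $\delta$ small,
\begin{equation}\label{barrier}
-\Delta_{g_0}W-C_1q\rho^{-2}W\geq C^{-1}\big(1+\delta^{2\alpha}\rho^{-2}W\big).
\end{equation}
To check this we may use the flat Laplacian, since the difference is at most $Cq\rho^{-2}W$. Near a point source, $-\Delta r^{-1/4}=\frac3{16}r^{-9/4}$ and $q\leq\delta L+1/R$, which suffices. Near a rod,
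$$-\Delta W\geq\alpha^2(\delta^2+r^2)^{\alpha/2-1}+\tfrac14\rho^{-2}\omega-C\delta^{2\alpha-2}\,\mathbf 1_{\{d\leq2r_0\delta\}} .$$
The first term is at least $C^{-1}(1+\delta^\alpha(\delta+r)^{-2})$, and it absorbs the third. Where $d\geq r_0\delta$, the function $\rho$ is comparable to $\delta+r$, the weight is bounded, and $q\leq C\delta L\ll\delta^\alpha$. Where $d\leq r_0\delta$, we have $\omega\geq\delta^{2\alpha}$ and $q\leq\delta L+\delta^{1/2}(\delta/\rho)^{1/2}\ll\omega$, so $qW$ is a small multiple of $\omega$. This proves \eqref{barrier}.

Let $\|h\|$ be the supremum over $M$ of $W^{-1}$ times the scale invariant $C^{2,1/2}$ norm of $h$ on the unwrapped ball of size $\rho$. Define $\|f\|'$ in the same way, using $\rho^2W^{-1}$ and $C^{0,1/2}$. After rescaling, these balls have uniformly bounded geometry, so the Schauder estimates are uniform. Let $\langle h\rangle$ be the average of the components of $h$ in the coframe $(dx,\hT)$, taken over the part of $\widehat{\mathcal T}$ at distance at least $r_0$ from all point sources and rods. If $h$ is invariant then $\langle h\rangle\in\mathcal S$. At the TN core over $p_j$, put
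$$\xi=\frac{x_1+x_2+x_3}{\sqrt3},\qquad \Psi=\nabla^2_{g_{core}}\xi,\qquad \Xi_j=\delta^{-5/4}\zeta(r/\delta)\,\Psi .$$
Then $|\Psi|\leq C\delta\rho^{-2}$, and $\|\Xi_j\|'$ is comparable to $1$.

\begin{thm}\label{inverse}
Let $\delta$ be small. For every invariant $f$ there are a unique invariant $h$, a unique $J\in\mathcal S$ and a unique $\gamma\in\R^{m+1}$ with
$$\mathcal Lh=f+\widehat J+\sum_j\gamma_j\Xi_j,\qquad \langle h\rangle=0,\qquad \int\langle h,\Xi_j\rangle=0\quad(0\leq j\leq m).$$
They satisfy $\|h\|+|J|+|\gamma|\leq C\delta^{-2\alpha}\|f\|'$. Moreover, every invariant vector field $Z$ with $\langle Z\rangle=0$ satisfies $\|Z\|\leq C\delta^{-2\alpha}\|\nabla^*\nabla Z\|'$.
\end{thm}

\begin{proof}
There are as many constraints as extra unknowns, so the problem has index zero and it is enough to prove the estimate. If it fails, there is a sequence with $\delta\to0$, convergent parameters, $\|h\|+|J|+|\gamma|=1$ and $\delta^{-2\alpha}\|f\|'\to0$. Passing to subsequences, we show that $|h|/W\to0$ in three regions in turn.

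Over compact subsets of the complement of the point sources and rods, the components of $h$ are bounded in $C^{2,1/2}$ and the fibres shrink to points. So they converge to a matrix function $h_\infty(x)$ with $-\frac12\Delta h_\infty=\lim J$. This function is bounded near the rods and is at most $Cr^{-1/4}$ near the points, so its singularities are removable. Integrating over $T^3$ gives $J\to0$. Then $h_\infty$ is constant, and it vanishes because $\langle h\rangle=0$.

At a core, we unwrap the flat directions, rescale lengths by $1/\epsilon$, and divide $h$ by the value of $W$ at an arbitrary base point in the core. The limit satisfies the hypotheses of Theorem \ref{liouville}. Hence $\gamma\to0$, and the limit vanishes at the AH cores. At a TN core, $\Z_3$-invariance makes the limit a multiple of $\nabla^2\xi$. The flat directions there have a fundamental domain which stays bounded after rescaling. So the condition $\int\langle h,\Xi_j\rangle=0$, divided by the volume of this domain, passes to the limit and forces the multiple to vanish. Thus $|h|/W\to0$ uniformly on $\{\rho\leq R\epsilon\}$.

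We now know that $|h|/W\to0$ on the boundary of the necks. Suppose that it has a positive maximum $A$ at an interior point of a neck. At that point Kato's inequality gives
$$A\,\Delta_{g_0}W\geq\Delta_{g_0}|h|\geq-C_1\big(|f|+|J|+q\rho^{-2}AW\big).$$
By \eqref{barrier}, $A\leq C(\delta^{-2\alpha}\|f\|'+|J|)\to0$. Hence $\sup_M|h|/W\to0$. The Schauder estimates give $\|h\|\to0$, a contradiction.

The proof for vector fields is the same, except at the cores. There the norm of the limit is subharmonic and decays as $\rho\to\infty$, so it vanishes by the maximum principle.
\end{proof}

We can now solve the nonlinear equation modulo the zero modes. Theorem \ref{error} gives
$$\|\Phi(g_0)-\delta\widehat E\|'\leq C\delta^{3/2-2\alpha}L,$$
where the largest contribution comes from $\rho\sim\delta^2$. Write $\Phi(g_0+h)=\Phi(g_0)+\mathcal Lh+\mathcal Q(h)$. On the ball $\|h\|\leq\delta^{7/5}$, the unweighted scale invariant norm of $h$ is at most $C\delta^{9/10+2\alpha}$. Hence
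$$\|\mathcal Q(h)-\mathcal Q(h')\|'\leq C\delta^{9/10+2\alpha}\|h-h'\|$$
on this ball. Since $\delta^{3/2-4\alpha}L\ll\delta^{7/5}$, Theorem \ref{inverse} and the contraction principle give a unique solution, subject to the constraints of Theorem \ref{inverse}, of
\begin{equation}\label{reduced}
\Phi(g_0+h)=\delta\widehat{E(P)}+\widehat J+\sum_j\gamma_j\Xi_j,\qquad \|h\|+|J|+|\gamma|\leq\delta^{7/5}.
\end{equation}
For fixed $K$, we identify the manifolds for different $(P,t)$ by a smooth family of equivariant diffeomorphisms. The data of the contraction then vary continuously, and so do $J$ and $\gamma$.

\subsection{Estimates of the forces}

The coefficient $\gamma_j$ measures the force on the TN core at $p_j$. We compute it to leading order.

\begin{thm}\label{force}
There are positive numbers $A_j$, continuous in $(P,t)$, such that $A_j\gamma_j=F_j(P,t)+o(1)$ uniformly as $\delta\to0$, where
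\begin{equation}\label{F}
F_j=\delta^{-2}\sum_{p\neq p_j}\mu_{p_j}\mu_p\,(1-\nu_{p_j}\cdot\nu_p)^2\,\partial_\xi\mathcal G(p_j-p)+F_j^{rod}.
\end{equation}
The functions $F_j$ are continuous and independent of $K$. For fixed $P$, the term $F_j^{rod}$ is bounded on the whole simplex $0<t_0<\dots<t_m<1$.
\end{thm}

\begin{proof}
Write $\mu=\mu_{p_j}$ and $\nu=\nu_{p_j}$. Put $R=\delta^{1/4}$ and $\zeta_R=\zeta(r/R)$. We pair \eqref{reduced} with $\zeta_R\Psi$ using $g_{core}$, and divide by the volume of $T^k$. The right side gives a positive multiple of $\gamma_j$, with an error $O(\delta^2R)$.

For the left side, write $g=g_{core}+h'$ with $h'=\eta H+h$. Up to two derivatives, $H=O(\delta\rho)$ and $h=O(\delta^{7/5}\rho^{-1/4})$. By \eqref{DRic},
$$\Phi(g)=\tfrac12\Delta_Lh'+\tfrac12\pounds_{Bh'-X}\,g_{core}+O\big(\delta+\delta^{14/5}\rho^{-5/2}\big),$$
where the operators are those of $g_{core}$. The last term contributes $O(\delta^2R+\delta^{23/10})=o(\delta^2)$.

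Since $\Psi$ is divergence free and $\Delta_L\Psi=0$, integrating the other two terms by parts leaves integrals over the shell $R\leq r\leq2R$. On this shell $h=O(\delta^{7/5-1/16})=o(\delta R)$. So $h'=H^1+o(\delta R)$, where $H^1$ is the linear Taylor term of $H$ at $p_j$. In flat space $BH^1=0$, by the identity preceding \eqref{lin} and the radial gauge for $A_{p_j}$. Hence $Bh'-X=o(\delta)$ on the shell, and the Lie derivative term contributes $o(\delta^2)$.

The leading part $\Psi^0$ of $\Psi$ is read off from the linearized Christoffel symbols of \eqref{GH}. With $u=\mu/2r$, base indices $a,b,i$ and $\xi_i=\partial_i\xi$, its nonzero components are
$$\Psi^0_{ab}=\tfrac12(\delta_{ab}\partial_\xi u-\xi_a\partial_bu-\xi_b\partial_au),\qquad \Psi^0_{\nu\nu}=-\tfrac12\partial_\xi u,\qquad \Psi^0_{a\nu}=\tfrac12\varepsilon_{iab}\,\xi_i\partial_bu .$$
They are harmonic and homogeneous of degree $-2$. By Green's formula, the remaining term equals, up to $o(\delta^2)$,
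\begin{align*}
-\frac12\int_{R\leq r\leq2R}\langle H^1,\Delta(\zeta_R\Psi^0)\rangle&=-\frac3{2R}\int_{r=R}\langle H^1,\Psi^0\rangle\\
&=\pi\mu\Big[\tfrac12\partial_\xi H^1_{aa}-\xi_b\partial_aH^1_{ab}-\tfrac12\partial_\xi H^1_{\nu\nu}+\varepsilon_{iab}\,\xi_i\partial_bH^1_{a\nu}\Big].
\end{align*}
Here we used $\frac3R\int_{r=R}(x-p_j)_b\,\partial_au=-2\pi\mu\,\delta_{ab}$. Now substitute \eqref{h1}. The last term in the bracket is minus the $\xi$ component of $\operatorname{curl}(\nu\cdot A_{p_j})$. So a point source $p$ contributes
$$\Big(\tfrac32-1+\tfrac12(\nu\cdot\nu_p)^2-\nu\cdot\nu_p\Big)\partial_\xi u_p=\tfrac12(1-\nu\cdot\nu_p)^2\,\partial_\xi u_p$$
to the bracket. In particular the regular part of the field of $p_j$ itself contributes nothing. The rods contribute a linear combination of first derivatives of the $U_i$ at $p_j$, and $U_i/\delta$ is a fixed smooth function near all of $\mathcal D$. Dividing by $\pi\delta^2/2$ gives \eqref{F}.
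\end{proof}

\subsection{Balancing the sources}\label{balance}

We first study $F=(F_0,\dots,F_m)$ at $P=P_*$, where the $v_j$ are mutually orthogonal and $c<\frac12$. Put $\bar\mu_j=|v_j|/\delta$, so that the mass at the origin is $-4c\bar\mu_0\delta$. The only sources which can approach $p_j$ are those on $\mathcal D$ at $z=0$, $\pm t_i$ and $2-t_i$. By \eqref{charges}, their couplings $(1-\nu_{p_j}\cdot\nu_p)^2$ are as follows.
\begin{center}
\begin{tabular}{c|cccc}
 & $z=0$ & $z=-t_j$ & $z=2-t_j$ & $z=\pm t_i,\ 2-t_i\ \ (i\neq j)$\\ \hline
$j=0$ & $(1-c)^2$ & $4s^4$ & $4c^4$ & $1$\\
$j\geq1$ & $1$ & $4$ & $4$ & $1$
\end{tabular}
\end{center}
The singular part of $\partial_\xi\mathcal G(p_j-p)$ is $\frac16\partial_{t_j}|t_j-z|^{-1}$. Using the identity $s^4-4c(1-c)^2=(1-c)^4$, we find that $6F-\nabla\mathcal U$ is bounded on the simplex, where
\begin{align*}
\mathcal U={}&\bar\mu_0^2\Big(\frac{(1-c)^4}{t_0}+\frac{c^4}{1-t_0}\Big)+\sum_{j\geq1}\bar\mu_j^2\Big(\frac1{t_j}+\frac1{1-t_j}\Big)\\
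&+\sum_{i<j}\bar\mu_i\bar\mu_j\Big(\frac1{t_j-t_i}+\frac1{t_j+t_i}+\frac1{2-t_i-t_j}\Big)-4c\sum_{j\geq1}\frac{\bar\mu_0\bar\mu_j}{t_j}.
\end{align*}
For $n=5$ only the first term is present, and $F_0$ runs from $-\infty$ to $+\infty$ as $t_0$ runs from $0$ to $1$.

In general, choose a point $t^*$ of the simplex, with $t_0^*<(1-2c)t_1^*$ if $m\geq1$. For an affine function $l$ we have
$$(t-t^*)\cdot\nabla\frac1l=\frac{l(t^*)}{l^2}-\frac1l .$$
Only the last sum in $\mathcal U$ has negative coefficients. By convexity of $z^{-2}$, its $j$-th term contributes at least
$$-\frac{4c\bar\mu_0\bar\mu_jt_j^*}{t_j^2}\geq-2c\bar\mu_0\bar\mu_jt_j^*\Big(\frac1{(t_j-t_0)^2}+\frac1{(t_j+t_0)^2}\Big)$$
to $(t-t^*)\cdot\nabla\mathcal U$. This is strictly dominated by the terms with $l=t_j\mp t_0$, since $t_j^*-t_0^*>2ct_j^*$. Therefore
$$(t-t^*)\cdot F(P_*,t)\geq\sum_l\big(C^{-1}l^{-2}-Cl^{-1}\big)-C,$$
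where $l$ runs over the denominators in $\mathcal U$. One of these vanishes on each face of the simplex, so the right side tends to $+\infty$ at the boundary.

We can now fix the parameter set. Let $\Sigma$ be a slightly smaller closed simplex containing $t^*$ in its interior, with $(t-t^*)\cdot F(P_*,t)>0$ on $\partial\Sigma$. Let $\mathcal B$ be a closed ball about $P_*$, so small that this inequality holds for all $P\in\mathcal B$ and that $P_*$ is the only zero of $E$ in $\mathcal B$. On $\mathcal B\times\Sigma$, the linear homotopy from $(E,F)$ to $(E,t-t^*)$ has no zeros on the boundary. By Theorem \ref{zero}, $(E,F)$ thus has degree $\pm1$. By \eqref{reduced} and Theorem \ref{force}, the continuous map
$$(P,t)\mapsto\big(E(P)+J/\delta,\ A_0\gamma_0,\dots,A_m\gamma_m\big)$$
converges uniformly to $(E,F)$. So it has a zero for every large even $K$. At this zero $\Phi(g)=0$, and $P\to P_*$ as $K\to\infty$.

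It remains to remove the gauge term. Equation \eqref{Phi} is elliptic, so $g$ is smooth. Applying the contracted Bianchi identity to it gives
$$(\nabla^*\nabla-\Ric)_g\,X=0 .$$
The Killing fields $\partial_{y_3},\dots,\partial_{y_k}$ of $g$ satisfy the same equation, and their averages span the $\widehat G$-invariant constant vectors. Subtracting a combination of them from $X$, we get an invariant solution $Z$ with $\langle Z\rangle=0$. The operator $(\nabla^*\nabla-\Ric)_g$ differs from $(\nabla^*\nabla)_{g_0}$ by an operator of norm $O(\delta^{9/10})$ from $\|\cdot\|$ to $\|\cdot\|'$. This follows from the bound on $h$ and from $\rho^2\Ric(g_0)=O(\delta L)$. The last part of Theorem \ref{inverse} then gives $Z=0$. Hence $X$ is a Killing field, and
$$\Ric(g)=\delta\kappa\,g,\qquad \kappa=\kappa_n+o(1).$$

\subsection{Estimates of diameter and first eigenvalue}

We claim that $(M_K,g)$, with normalized volume, converges to the flat orbifold $T^3/G$ in the measured Gromov--Hausdorff sense. We have $g=(1+o(1))g_0$. Outside the $\sqrt\delta$-neighbourhoods of the point sources and rods, $g_0=(1+o(1))(|dx|^2+|\hT|^2)$ and the fibres have diameter $O(\delta)$. These neighbourhoods carry a vanishing fraction of the volume, and each of their points is within $O(\sqrt\delta)$ of the complement. Lifting paths which avoid them shows that distances in $M_K$ exceed those in $T^3/G$ by at most $o(1)$. For the reverse inequality, compose the projection with the map which contracts each neighbourhood radially to its point or rod. The result extends over the cores. It is $(1+o(1))$-Lipschitz, because $|dx_i|=1+o(1)$ throughout the neighbourhood of a rod parallel to $x_i$. This proves the claim, and the diameter tends to $D_0=\operatorname{diam}(T^3/G)$.

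Under measured Gromov--Hausdorff convergence with a lower Ricci bound and bounded diameter, each eigenvalue of the Laplacian converges to the corresponding eigenvalue of the limit \cite{CC}. So we need the first $G$-invariant eigenvalue of $T^3$. The modes are $e^{i\pi w\cdot x/2}$ with $w\in\Z^3$. Invariance under $\tau$ forces $w_1+w_2+w_3$, and hence $|w|^2$, to be even. The modes $w=(\pm1,\pm1,0)$ change sign under $\sigma_0\sigma_1\sigma_2$, and their cyclic permutations are excluded in the same way. The next value is $|w|^2=4$, and $\cos\pi x_1$ is invariant. Hence $\lambda_1(g)\to\pi^2$.

Finally, multiplying $g$ by $\kappa/((n-1)K)$ makes the Einstein constant equal to $n-1$ and gives the stated asymptotics of $D$ and $\lambda_1$. This completes the proof of Theorem \ref{main}.

\section{Concluding Remarks}

We have shown that in every dimension $n\geq5$ the Einstein equation puts no lower bound on the diameter and no upper bound on the first eigenvalue. In particular, the field equations of type IIB supergravity do not bound the spin 2 gap of smooth $AdS_5\times M^5$ solutions supported by five-form flux alone.

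This is a statement about classical solutions. We do not claim that they are supersymmetric, and for $n=5$ the Sasaki--Einstein bound announced in \cite{Aikot} would rule this out at large $K$. We have not studied their stability, and non-supersymmetric AdS vacua are conjectured to decay \cite{OV}. We therefore do not claim the existence of dual four-dimensional CFT's. Nor does the result decide the conjecture of \cite{CJVXY} on the lightest operator of arbitrary spin. It does show that a bound on the spin 2 gap of such $AdS_5$ vacua, if there is one, needs an input beyond the field equations, such as supersymmetry or stability. A natural next step is to compare the masses of the light modes found above, namely the shape of the fibre and the positions of the Taub--NUT cores, with the Breitenlohner--Freedman bound.

\end{document}
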